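\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\Fill}{\operatorname{fill}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{On Siegel discs of entire functions and Lakes of Wada}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
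An entire function $f$ is injective on any invariant Siegel disc $\Delta$. Is it also injective on $\partial\Delta$? The question goes back to a theorem of Herman from 1985, in which this property is a hypothesis.

We show that it can fail at every boundary point but one. For each $k\geq 2$, we construct a transcendental entire function for which $\Delta$ and $k-1$ further components of $f^{-1}(\Delta)$ all have the same boundary. In particular, a Siegel disc can be one of the Lakes of Wada. We also show that injectivity on the boundary can fail for any prescribed Brjuno rotation number, such as the golden mean.

The proofs adapt the winding channels of Rempe-Gillen and Sixsmith to a domain on which the function is required to act as a rotation.
\end{abstract}
\maketitle

\section{Introduction}

Some forty years ago, Herman \cite{herman} proved that the boundary of a Siegel disc contains a critical point under three hypotheses: the rotation number is Diophantine, the disc is relatively compact in the domain of the map, and the map is injective on its boundary. (A \emph{Siegel disc} is an invariant Fatou component on which the map is conformally conjugate to an irrational rotation; see \cite{milnor} for background.) The third hypothesis has been the main obstacle in later applications of this theorem \cite{cheritatroesch,rempe}, and it raises the following problem.

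\begin{question}[Injectivity on the boundary]\label{q:main}
Let $\Delta$ be a Siegel disc of an entire function $f$. Is $f$ injective on $\partial\Delta$?
\end{question}

This is true when $\partial\Delta$ is a Jordan curve, as it is for rational maps with rotation number of bounded type \cite{zhang}. We refer to \cite{dlz} for recent progress on polynomials, and for questions about how much of their rigidity survives for entire functions. Wilder boundaries were analysed by Rogers \cite{rogers}, and Ch\'eritat \cite{cheritat} constructed a locally defined holomorphic map whose Siegel disc is bounded by a pseudo-circle; that map is injective. Rempe \cite{rempe} proved that, if $f$ has a bounded set of singular values and $\Delta$ is unbounded, then $f$ is not a homeomorphism of $\partial\Delta$. This does not produce two points with the same image, since $f|_{\partial\Delta}$ need not be proper or surjective. To our knowledge, no Siegel disc was known on whose boundary the map is not injective.

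Our principal result answers Question~\ref{q:main} in the negative.

\begin{thm}[Siegel discs as Lakes of Wada]\label{thm:wada}
Let $k\geq2$ and $\omega=e^{2\pi i/k}$. There is a transcendental entire function $f$, satisfying $f(\omega z)=f(z)$, with a Siegel disc $\Delta$ such that $\Delta,\omega\Delta,\dots,\omega^{k-1}\Delta$ are distinct Fatou components and
\[ \partial\Delta=\partial(\omega\Delta)=\dots=\partial(\omega^{k-1}\Delta). \]
In particular, every point of $\partial\Delta\setminus\{0\}$ is one of $k$ distinct points of $\partial\Delta$ with the same image under $f$.
\end{thm}

Three or more disjoint domains with a common boundary are called \emph{Lakes of Wada}. Mart\'i-Pete, Rempe and Waterman \cite{mrw} showed that wandering domains of an entire function can form such lakes. By Theorem~\ref{thm:wada}, so can a Siegel disc and its preimages.

In connection with Makienko's conjecture, Eremenko \cite{eremenko} asked whether a map can have higher degree on the boundary of an invariant domain than in the domain itself, and singled out the case where it is one-to-one inside. Smooth branched coverings of the sphere with Lakes of Wada were constructed in \cite{iprx}. Theorem~\ref{thm:wada} shows that the increase of degree can occur for a holomorphic map of the plane.

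\subsection*{Prescribed rotation numbers}
The rotation number in Theorem~\ref{thm:wada} is produced by a limiting process, and we do not control it. However, the failure of injectivity does not depend on arithmetic.

\begin{thm}[Non-injectivity for a given rotation number]\label{thm:brjuno}
Let $\theta$ be a Brjuno number, for example a Diophantine number. There is a transcendental entire function $f$ with a Siegel disc $\Delta$ of rotation number $\theta$ such that $f$ is not injective on $\partial\Delta$.
\end{thm}

\begin{rmk}[What is not proved]
Our Siegel discs are unbounded, so the theorems do not settle the corresponding questions for bounded Siegel discs or for rational maps. We also do not claim that $\partial\Delta$ is the whole Julia set.
\end{rmk}

\subsection*{Structure}
Section~\ref{sec:overview} outlines the construction and records where its ingredients come from. Section~\ref{sec:prelim} contains three technical lemmas, and Section~\ref{sec:config} describes the finite stages of the construction. We add channels to the Siegel disc in Section~\ref{sec:channels}, and control where they go in Section~\ref{sec:long}. Both theorems are deduced in Section~\ref{sec:proofs}.

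\subsection*{Notation and terminology}
Fix $k\geq 2$ and $\omega=e^{2\pi i/k}$. The \emph{copies} of a set $A$ are the sets $\omega^jA$, $0\leq j<k$, and $A^*$ is their union. A set is \emph{symmetric} if $A=A^*$, and a function is \emph{symmetric} if $g(\omega z)=g(z)$. We write $B(r)=\{|z|<r\}$, $\ov B(r)=\{|z|\leq r\}$ and $\D=B(1)$.

For compact $A$, we write $\Fill(A)$ for the union of $A$ and its bounded complementary components, and call $A$ \emph{full} if $A=\Fill(A)$. We use two facts about a full set $A$ without comment. First, any compact subset of $\C\setminus A$ is disjoint from $\Fill(A')$ whenever $A'$ lies in a sufficiently small neighbourhood of $A$. Second, by Janiszewski's theorem, the union of $A$ with an arc that meets it in a connected set is full.

\section{An overview of the construction}\label{sec:overview}

Rempe-Gillen and Sixsmith \cite[Section~4]{rs} enlarge a Jordan domain by a thin channel that winds around critical values. A lift of the channel then changes sheets, and reaches other preimage components. Repeating this through a sequence of ``partial configurations'', they obtain disjoint simply-connected domains with connected preimages and a common boundary.

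We use the same device. Let $g$ be symmetric and act as a rotation on a Jordan domain $D$. Suppose that an arc $\alpha_0$ joins $\partial D$ to the critical point $0$. Consider a channel that runs out along $g(\alpha_0)$, turns around the critical value and runs back. It has a lift that runs out along $\alpha_0$ and back along $\omega\alpha_0$. If $\alpha_0$ passes close to every point of $\partial D$, then this lift passes close to every point of $\omega\,\partial D$.

In \cite{rs} the function is fixed and the domains need not be invariant. Here a channel can be added only together with its images and preimages, and these must be disjoint. We therefore build the function along with the domain. At each stage it is prescribed only on a compact set, and part of $\partial D$ is left \emph{free}. The chain of channels begins and ends in the free part, where the function can still be changed.

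It remains to make $\alpha_0$ pass close to all of $\partial D$. For this we change the rotation number slightly, so that the rotation disc acquires spiral arms, and let $\alpha_0$ run along one of them. This step uses Ch\'eritat's holomorphic version \cite{cheritat} of the method of Anosov and Katok \cite{ak}. The other tools are Runge's theorem, used in the manner of Eremenko and Lyubich \cite{el}, and Shishikura's principle of quasiconformal surgery \cite{shishikura}. Lemma~\ref{lem:chi} is an explicit variant of the exposing of boundary points in \cite{fw}.

\section{Preliminary results}\label{sec:prelim}

Orbits of a map defined on a set $W$ are followed for as long as they stay in $W$.

\begin{lem}[Straightening]\label{lem:straight}
Let $W$ be a symmetric open set, and let $G\colon W\to\C$ be symmetric, $M$-quasiregular and nowhere locally constant. Let $\psi\colon\D\to W$ be an $M$-quasiconformal embedding with $\psi(0)=1$ and $G(\psi(\zeta))=\psi(\lambda\zeta)$, where $|\lambda|=1$. Suppose that $G$ is holomorphic near each point outside $\psi(\D)^*\cup E$, where $E$ is a closed set that no orbit visits more than $N$ times.

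Then there is an $M^{N+1}$-quasiconformal map $w\colon\C\to\C$, fixing $0$ and $1$ and commuting with $z\mapsto\omega z$, such that $w\circ\psi$ and $w\circ G\circ w^{-1}$ are holomorphic. If $N$ is fixed and $M\to1$, then $w$ tends to the identity locally uniformly.
\end{lem}
\begin{proof}
On $\psi(\D)$, take the push-forward of the standard conformal structure; it is invariant under $G$. Pull it back to all points whose orbits enter $\psi(\D)$. Use the standard structure outside $W$. At each remaining point, pull back the standard structure from a time after the last visit of the orbit to $E$.

The resulting structure is symmetric and $G$-invariant, and has dilatation at most $M^{N+1}$. Let $w$ integrate it and fix $0$ and $1$. By uniqueness, $w(\omega z)=aw(z)$ for some $a$, and $a=\omega$ because $w$ preserves orientation. The last claim follows from compactness of normalised quasiconformal maps.
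\end{proof}

We call an arc \emph{smooth} if it has an injective $C^2$ parametrisation with non-vanishing derivative.

\begin{lem}[Extension along an arc]\label{lem:arc}
Let $\gamma,\tilde\gamma\colon[0,1]\to\C$ be smooth arcs. Suppose that $h$ is conformal near $\gamma(0)$, with $h\circ\gamma=\tilde\gamma$ near $0$. Then there is a $C^1$ diffeomorphism $G$, defined near $\gamma$, such that $G\circ\gamma=\tilde\gamma$, $G=h$ near $\gamma(0)$, and $\bar\partial G=0$ on $\gamma$.
\end{lem}
\begin{proof}
Extend both arcs slightly. The map $\gamma(x)+iy\gamma'(x)\mapsto\tilde\gamma(x)+iy\tilde\gamma'(x)$ is a $C^1$ diffeomorphism near $\gamma$, with complex-linear derivative on $\gamma$. It agrees with $h$ to first order along an initial piece of $\gamma$. Patch the two maps together there with a cut-off function.
\end{proof}

\begin{lem}[Thin channels]\label{lem:chi}
Let $|\lambda|=1$ and $N\geq1$. Let $U$ be a small disc around $1$ such that the discs $\lambda^{-j}U$, $0\leq j\leq N$, are pairwise disjoint, and set
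\[ X=\ov\D\cup\bigcup_{j=0}^{N-1}\lambda^{-j}[1,2]. \]
There are smooth embeddings $\chi_\eps\colon\ov\D\to\C$ with the following properties as $\eps\to0$.
\begin{enumerate}[(a)]
\item The dilatation of $\chi_\eps$ tends to $1$, and $\chi_\eps(\D)$ is star-shaped about $0$.
\item $\chi_\eps$ tends to the identity locally uniformly in $\D$, and $\chi_\eps(\ov\D)\to X$ in the Hausdorff metric.
\item $\chi_\eps$ is the identity outside $\bigcup_{j<N}\lambda^{-j}U$, and $\chi_\eps(U\cap\ov\D)$ lies within $o(1)$ of $U\cup[1,2]$.
\item $\chi_\eps(\lambda\zeta)=\lambda\chi_\eps(\zeta)$ for $\zeta\notin U\cup\lambda^{-N}U$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\eta\colon\C\to[0,1]$ be smooth, supported in $U$, and equal to $1$ near $1$. Put $a=1-2^{-1/\eps}$, $\ell(\zeta)=-\log(1-a\zeta)$ and
\[ \chi_\eps(\zeta)=\zeta\exp\Bigl(\eps\sum_{j=0}^{N-1}(\eta\ell)(\lambda^j\zeta)\Bigr). \]
On $\ov\D$ we have $|\im\ell|\leq\pi/2$ and $-\log2\leq\re\ell\leq\ell(1)=(\log2)/\eps$. Moreover, $\ell$ and $\ell'$ are bounded independently of $\eps$ outside any neighbourhood of $1$. This gives (b) and (c), and (d) holds because the sum telescopes.

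Write $\chi_\eps(e^u)=e^{T(u)}$ for $\re u\leq0$, where $T(u+2\pi i)=T(u)+2\pi i$. Since $\re(\zeta\ell'(\zeta))\geq-1/2$ on $\ov\D$, we have $\re\partial T\geq1-O(\eps)$ and $\bar\partial T=O(\eps)$. Integrating along segments shows that $T$ is injective and that $\im T(iy)$ increases with $y$. So $\chi_\eps$ is an embedding, and (a) holds.
\end{proof}

\section{Partial configurations}\label{sec:config}

Let $D$ be a Jordan domain with analytic boundary, and let $Y\supset\ov D$ be compact. A point of $\partial D$ is \emph{free} if $Y$ coincides with $\ov D$ near this point. Suppose that $Y=\Fill(K\cup\ov D^*)$, where $K$ is compact and the copies of $\ov D$ are disjoint. Then a point of $\partial D\setminus K$ is free as soon as some curve joins it to $\infty$ without meeting $K\cup\ov D^*$ again.

\begin{defn}[Partial configuration]\label{def:config}
A \emph{partial configuration} $(Y,g,D,\alpha)$ consists of the following.
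\begin{enumerate}[(a)]
\item A symmetric full compact set $Y$, and a symmetric function $g$ that is holomorphic and nowhere locally constant near $Y$.
\item A domain $D=\phi(\D)$ with $\ov D\subset Y$. Here $\phi$ is conformal near $\ov\D$, $\phi(0)=1$ and $g(\phi(\zeta))=\phi(\lambda\zeta)$, where $\lambda=e^{2\pi i\theta}$ and $\theta$ is irrational.
\item A sequence $\alpha=(\alpha_0,\dots,\alpha_m)$ of arcs with $m\geq1$ and $\alpha_{j+1}=g(\alpha_j)$, called the \emph{hair}. Each $\alpha_j$ starts on $\partial D$ and meets $\ov D^*$ nowhere else. Furthermore:
\begin{itemize}
\item $\alpha_0$ ends at $0$, and $\alpha_0,\dots,\alpha_{m-1}\subset Y$;
\item $\alpha_m$ meets $Y$ only in its initial point, which is free, and the copies of $\alpha_m$ are pairwise disjoint;
\item $g^m(z)=F(z^k)$ near $\alpha_0$, where $F$ is conformal near $\{z^k\colon z\in\alpha_0\}$.
\end{itemize}
\end{enumerate}
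\end{defn}

Since $g$ is symmetric, and conformal near $\ov D$, the copies of $\ov D$ are pairwise disjoint.

We say that $(Y,g,D,\alpha)$ can be \emph{approximated} by configurations with a given property if the following holds. For all compact sets $L\subset\interior Y$ and $E\subset D$, and all $\eps>0$, there is a configuration $(Y',g',D',\alpha')$ with this property such that $L\subset\interior Y'$, $E\subset D'$ and $|g'-g|<\eps$ on $L$. This notion is transitive.

\begin{obs}[Adjusting the hair]\label{obs:hair}
We may enlarge $Y$ slightly so that $\alpha_0,\dots,\alpha_{m-1}\subset\interior Y$, and we do so whenever convenient.

Moreover, $\alpha_m$ has a neighbourhood $O$ with the following property. Let $G$ be symmetric, holomorphic near $0$, and sufficiently $C^1$-close to $g$ near $\alpha_0\cup\dots\cup\alpha_{m-1}$. Then every arc in $O$ that ends at $G^m(0)$ can be pulled back $m$ times along the hair, to an arc ending at $0$.
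\end{obs}
\begin{proof}
For the first claim, add to $Y$ a small closed neighbourhood of the copies of these arcs, and fill the resulting set. For the second, write $G^m(z)=F_G(z^k)$. Since $F_G$ is $C^1$-close to $F$, it has an inverse, close to $F^{-1}$, on a fixed neighbourhood of $\alpha_m$.
\end{proof}

The next lemma lets us change the function on either side of $\partial D$.

\begin{lem}[Gluing]\label{lem:glue}
Given a partial configuration, let $\mathcal A=\phi(\{r_1\leq|\zeta|\leq r_2\})$, where $1<r_1<r_2$ and $r_2$ is close to $1$. Let $\eta$ be smooth and symmetric, equal to $1$ on $\phi(\ov B(r_1))^*$ and to $0$ outside $\phi(B(r_2))^*$. Let $W$ be a bounded symmetric open set such that $\ov W$ misses $\phi([r_1,r_2]\zeta_0)$ for some $\zeta_0\in\partial\D$.

Suppose that $u_n$ and $h_n$ are symmetric, holomorphic near $\ov W\cup\mathcal A^*$ and $\phi(\ov B(r_2))^*$ respectively, and tend to $g$ uniformly on a neighbourhood of $\mathcal A$. Then
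\[ G_n=u_n+\eta\cdot(h_n-u_n) \]
is holomorphic on $W\setminus\mathcal A^*$, and quasiregular on $W$ with dilatation tending to $1$. There is $N$ such that, for large $n$, no orbit of $G_n|_W$ visits $\mathcal A^*$ more than $N$ times.
\end{lem}
\begin{proof}
Near $\mathcal A$ we have $G_n\to g$ in $C^1$ and $g'\neq0$, which gives the claim on the dilatation. Since $\theta$ is irrational, there is $N$ such that every point of $\mathcal A^*$ is mapped outside $\ov W$ by one of $g,\dots,g^{N-1}$. For large $n$, the same is true of $G_n$.
\end{proof}

We shall also need to move the end of the hair to another free point.

\begin{lem}[Prolonging the hair]\label{lem:prolong}
Given a partial configuration, let $\phi(\zeta)$ be the initial point of $\alpha_m$, and let $n\geq1$ be such that $\phi(\lambda^n\zeta)$ is free. After an arbitrarily small change of the hair that fixes the endpoints of its arcs, the following holds for all small $\delta>0$. Put
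\[ \beta_j=\phi(\lambda^j\zeta\cdot[1,1+\delta]),\qquad Y^+=\Fill(Y\cup\alpha_m^*\cup\beta_1^*\cup\dots\cup\beta_{n-1}^*). \]
Then there are a homeomorphism $w$ of $\C$, arbitrarily close to the identity on compact sets and conformal near $\ov D$, and a partial configuration $(w(Y^+),g',w(D),\alpha')$ such that $g'=w\circ g\circ w^{-1}$ near $w(Y)$ and
\[ \alpha'=(w(\alpha_0),\dots,w(\alpha_m),w(\beta_1),\dots,w(\beta_n)). \]
\end{lem}
\begin{proof}
By Observation~\ref{obs:hair}, we may assume that $\alpha_m$ is smooth, with $\alpha_m(t)=\phi((1+t)\zeta)$ for small $t$. For small $\delta$, the function $g$ is holomorphic near $Y^0=\Fill(Y\cup\beta_1^*\cup\dots\cup\beta_{n-1}^*)$. Also $\alpha_m$ meets $Y^0$ only in its initial point, so $Y^+=Y^0\cup\alpha_m^*$. Likewise $\beta_n$ meets $Y^+$ only in its initial point, near which $Y^+$ coincides with $\ov D$.

Lemma~\ref{lem:arc} gives a diffeomorphism $G$ near $\alpha_m$ that maps $\alpha_m$ onto $\beta_1$ and equals $g$ near an initial piece of $\alpha_m$. Let $\beta$ be the image under $g^{n-1}\circ G$ of the rest of $\alpha_m$; this is a subarc of $\beta_n$ at positive distance from $Y^+$. Let $\Omega$ be a symmetric neighbourhood of $Y^0$ whose closure misses $\beta$ and meets $\alpha_m$ only in the initial piece.

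Let $W$ be the union of $\Omega$ and the copies of a thin neighbourhood of $\alpha_m$. Extend $G$ to $W$ by symmetry and by setting $G=g$ on $\Omega$. As the neighbourhood becomes thinner, the dilatation of $G$ tends to $1$. An orbit that visits the set where $G$ is not holomorphic next follows $\beta_1,\dots,\beta_{n-1}$, and then leaves $W$ near $\beta$. So Lemma~\ref{lem:straight} applies with $N=1$ and $\psi(u)=\phi(r_0u)$, for $r_0>1$ close to $1$. Set $g'=w\circ G\circ w^{-1}$.
\end{proof}

\section{Adding channels}\label{sec:channels}

The following proposition enlarges the rotation disc along an arc whose orbit reaches the free region.

\begin{prop}[Adding a channel]\label{prop:channel}
Let $(Y,g,D,\alpha)$ be a partial configuration. Let $\Gamma$ be an arc starting on $\partial D$, and let $n\geq0$ be such that $\Gamma,\dots,g^{n-1}(\Gamma)\subset\interior Y$ and $g^n$ is conformal near $\Gamma$. Suppose that $A=g^n(\Gamma)$ meets $Y$ only in its initial point, which is free, and that the copies of $A$ and of $\alpha_m$ are all pairwise disjoint.

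Then, for every $\rho>0$, the configuration can be approximated by configurations $(Y',g',D',\alpha')$ with the same rotation number such that:
\begin{enumerate}[(a)]
\item every point of $\Gamma$ is within $\rho$ of $D'$;
\item each $\alpha'_j$ is within Hausdorff distance $\rho$ of $\alpha_j$;
\item $Y'\subset\Fill(Y_\rho\cup\ov{D'}^*)$, where $Y_\rho$ is the closed $\rho$-neighbourhood of $Y$.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume that $A$ starts at $\phi(1)$. Let $L\subset\interior Y$ be symmetric and compact. We may assume that its interior contains the arcs $\alpha_j$ for $j<m$ and $g^j(\Gamma)$ for $j<n$.

\emph{Step 1: the set on which $g$ is kept.}
The union of $L$ and the closure of $Y\setminus\ov D^*$ is disjoint from $A\cup\alpha_m$. Cover it by a finite symmetric family of small closed discs, with union $K_0$. Let $K$ be the union of $K_0$ and the closures of the bounded components of $\C\setminus(K_0\cup\ov D^*)$. Then $K\cup\ov D^*$ is full and lies close to $Y$, the set $K$ misses $A\cup\alpha_m$, and $\partial K$ lies in finitely many analytic curves. Fix a compact neighbourhood $K'$ of $K$ on which $g$ is holomorphic.

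Let $N\geq1$ be minimal with $\phi(\lambda^{-N})\notin K$. This exists since $\theta$ is irrational, and $N>n$.

\emph{Step 2: pulling back $A$.}
After a small perturbation, $A$ is a smooth and piecewise real-analytic arc $\gamma_0\colon[1,2]\to\C$, with $\gamma_0(t)=\phi(t)$ near $t=1$. We may also assume that, apart from this initial piece, $A$ avoids the finitely many points $g^j(c)$, where $1\leq j<N$, $g'(c)=0$ and $c,\dots,g^{j-1}(c)\in K'$.

For $j=1,\dots,N-1$, let $\hat\gamma$ be the lift of $\gamma_{j-1}$ under $g$ that starts at $\phi(\lambda^{-j})$. It meets no critical points while it stays in $K'$. If it never leaves $K$, put $\gamma_j=\hat\gamma$ and $\tau_j(t)=t$. Otherwise, by piecewise analyticity, there are $t_j<2$ and $\delta>0$ such that $\hat\gamma$ lies in $K$ on $[1,t_j]$ and outside $K$ on $(t_j,t_j+2\delta]$. We choose $\delta$ so small that the latter piece lies in $K'$ and misses $A^*\cup\alpha_m^*$. Then we put $\gamma_j=\hat\gamma\circ\tau_j$, where $\tau_j$ is smooth, $\tau_j'>0$, $\tau_j(t)=t$ on $[1,t_j+\delta]$, and $\tau_j(2)\leq t_j+2\delta$. Note that $\gamma_n$ is close to $\Gamma$.

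For $j\geq 1$, the map $g$ sends $\gamma_j$ injectively into $\gamma_{j-1}$, and $0\notin\gamma_j$. Hence the copies of each $\gamma_j$ are pairwise disjoint, and $\gamma_j$ meets $\ov D^*$ only in its initial point. Copies of different $\gamma_j$ are also disjoint from each other and from the hair. Indeed, we could map a common point forward until one of the two arcs became a copy of $A$ or of $\alpha_m$, and these meet none of the other arcs.

\emph{Step 3: extending $\phi$.}
Let $X$ be as in Lemma~\ref{lem:chi}. We define a map $\Phi$ near $X$, starting with $\Phi=\phi$ near $\ov\D$. Near $[1,2]$, extend $\Phi$ by Lemma~\ref{lem:arc}, so that $\Phi=\gamma_0$ on $[1,2]$. For $j\geq1$ and $x+iy$ near $[1,2]$, define inductively
\[ \Phi\bigl(\lambda^{-j}(x+iy)\bigr)=g^{-1}\Bigl(\Phi\bigl(\lambda^{1-j}(\tau_j(x)+iy\tau_j'(x))\bigr)\Bigr), \]
using the inverse of $g$ near $\gamma_j$. Then $\Phi$ is $C^1$ and injective on $X$, and its derivative is complex-linear and non-zero on $X$. So $\Phi$ embeds a neighbourhood of $X$, and the copies of the image are pairwise disjoint. By construction,
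\begin{equation}\label{eq:Phi}
g(\Phi(\zeta))=\Phi(\lambda\zeta)
\end{equation}
on a neighbourhood of $X\cap\Phi^{-1}(K)$.

\emph{Step 4: the new map.}
Choose the disc $U$ of Lemma~\ref{lem:chi} so small that the compact set $S=\Phi(\ov U\cup[1,2]\cup\lambda^{-N}\ov U)$ misses $K$, and that no arc of the hair starts in $\phi(\lambda^{-j}\ov U)$ for $j<N$. Let $\Omega$ be a symmetric neighbourhood of $K$ so small that $\ov\Omega$ misses $S\cup\alpha_m$ and \eqref{eq:Phi} holds near $X\cap\Phi^{-1}(\ov\Omega)$.

Put $\Psi=\Phi\circ\chi_\eps$ and $D_\eps=\Psi(\D)$. The dilatation of $\Psi$ tends to $1$ as $\eps\to0$. If $\eps$ is small and $\Psi(\zeta)\in\Omega$, then $\zeta\notin U\cup\lambda^{-N}U$, and hence $g(\Psi(\zeta))=\Psi(\lambda\zeta)$. So we obtain a symmetric quasiregular map $G$ on $W=\Omega\cup D_\eps^*$ by setting
\[ G=g\quad\text{on }\Omega,\qquad G(\omega^j\Psi(\zeta))=\Psi(\lambda\zeta)\quad\text{for }\zeta\in\D. \]
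Lemma~\ref{lem:straight}, with $E=\emptyset$, gives a map $w$ that tends to the identity as $\eps\to0$.

\smallskip
\noindent\emph{Claim.} For small $\eps$, every point outside $W$ can be joined to $\infty$ in $\C\setminus(K\cup D_\eps^*)$.

\smallskip
The set $Z=K\cup\Phi(X)^*$ is full, and $K\cup D_\eps^*$ lies within $o(1)$ of $Z$. Suppose that the claim fails at points $z_\eps$, along a sequence $\eps\to0$. We may assume that $z_\eps\to z$, and then $z\in Z\setminus\Omega$. By symmetry, we may write $z=\Phi(x)$ with $x\in X$, and $z_\eps=\Phi(x_\eps)$ with $x_\eps\to x$ and $x_\eps\notin\chi_\eps(\D)$. In particular $|x|\geq1$.

No $\gamma_j$ returns to $K$ after leaving it. So there is a radial segment $I$, running outwards from $x$ to a point just beyond $X$, such that $\Phi(I)$ misses $K$. The segment $(x_\eps/x)I$ misses the star-shaped domain $\chi_\eps(\D)$. For small $\eps$, its image under $\Phi$ therefore misses $K\cup D_\eps^*$. This image ends close to a fixed point outside $Z$, and so can be continued to $\infty$. This contradiction proves the claim.

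\emph{Step 5: the new configuration.}
Fix a small $\eps$, and then $r<1$ close to $1$. Put $D_r=\Psi(B(r))$ and $Y_r=\Fill(K\cup\ov{D_r}^*)$. By the claim, $Y_r\subset W$.

The hair is disjoint from the $\gamma_j$, and $\Psi=\phi$ near the parameters of its initial points. So we can extend each of its arcs radially inwards to $\partial D_r$, and the extended arcs meet $\ov{D_r}^*$ only in their initial points. All but the last lie in $K$. The last misses $K$, and its endpoint can be joined to $\infty$ by the claim. Hence it meets $Y_r$ only in its initial point, which is free.

Applying $w$ to $Y_r$, $D_r$ and these arcs, we obtain a partial configuration for $w\circ G\circ w^{-1}$. It has the stated properties, since $G=g$ near $L$, $\Psi\to\phi$ locally uniformly in $\D$, and $\ov{D_\eps}\to\Phi(X)\supset\gamma_n$.
\end{proof}

We now let a channel wind around the critical value.

\begin{cor}[Changing sheets]\label{cor:wind}
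For every $\rho>0$, a partial configuration $(Y,g,D,\alpha)$ can be approximated by configurations with the same rotation number such that every point of $\alpha_0\cup\omega\alpha_0$ is within $\rho$ of $D'$, and $\alpha_0'$ is within Hausdorff distance $\rho$ of $\alpha_0$.
\end{cor}
\begin{proof}
The map $\pi(z)=z^k$ is injective on $\ov D\cup\alpha_0$. So $\pi(\alpha_0)$ is an arc that joins the closed Jordan domain $\pi(\ov D)$ to $0$. Let $\tilde\Gamma$ be an arc that starts on $\pi(\partial D)$, runs closely along one side of $\pi(\alpha_0)$, turns once around $0$ in the positive sense, and returns along the other side. It stops just short of $\pi(\ov D)$, and is disjoint from $\pi(\alpha_0)$.

Let $\Gamma$ be the lift of $\tilde\Gamma$ under $\pi$ that starts on $\partial D$. It runs out along $\alpha_0$ and back along $\omega\alpha_0$. Its image $g^m(\Gamma)=F(\tilde\Gamma)$ runs along both sides of $\alpha_m$ without meeting it. If $\tilde\Gamma$ is close enough to $\pi(\alpha_0)$, then Proposition~\ref{prop:channel} applies with $n=m$.
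\end{proof}

A second use of channels is to make room for extending the function.

\begin{prop}[Extending the function]\label{prop:extend}
For all $R,\rho>0$, a partial configuration $(Y,g,D,\alpha)$ can be approximated by configurations with the same rotation number such that $\ov B(R)\subset\interior Y'$, and $\alpha'_0$ is within Hausdorff distance $\rho$ of $\alpha_0$.
\end{prop}
\begin{proof}
We may assume that $Y\cup\alpha_m\subset B(R)$. The complement of $Y\cup\alpha_m^*$ is connected, and so is its image under $z\mapsto z^k$. By lifting an arc in this image, we find an arc $A$ that satisfies the hypotheses of Proposition~\ref{prop:channel} with $n=0$, and ends outside $B(R+3)$. After applying that proposition, we may assume that $D$ contains a point outside $\ov B(R+2)$, and that
\[ Y\cup\alpha_m\subset Z_0=\Fill(\ov B(R+2)\cup\ov D^*). \]

Near a point of $\ov D$ of maximal modulus, $Z_0$ coincides with $\ov D$. The orbit of the initial point of $\alpha_m$ comes arbitrarily close to this point. Apply Lemma~\ref{lem:prolong} with a corresponding $n$ and small $\delta$, and let $Z=w(\Fill(Z_0\cup Y^+))$. After renaming, we have a partial configuration and a symmetric full compact set $Z\supset Y\cup\ov B(R+1)$. The last arc $\alpha_m$ meets $Z$ only in its initial point $z$, and $Z$ coincides with $\ov D$ in a disc $Q$ around $z$. Enlarging $Y$ and $Z$ slightly, we may assume that the other arcs lie in $\interior Y$.

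By Runge's theorem and averaging, there are symmetric polynomials $u_n$ that tend to $g$ uniformly near $Y$. Let $\Omega$ be a small symmetric neighbourhood of $Z\setminus Q^*$. Choose $1<r_0<r_1<r_2$ close to $1$, and put $W=\Omega\cup\phi(B(r_0))^*$. Then $Z\subset W$, and Lemma~\ref{lem:glue} applies with $h_n=g$ and $\phi(\zeta_0)=z$.

The maps $G_n$ equal $g$ on $\phi(B(r_1))$, and tend to $g$ in $C^1$ near $Y$. By Observation~\ref{obs:hair}, the hair persists for $G_n$ once we move the endpoint of $\alpha_m$ to $G_n^m(0)$. Now apply Lemma~\ref{lem:straight} to $G_n$ and $\psi(u)=\phi(r_0u)$, for large $n$, and take $Y'=w(Z)$ and $D'=w(D)$.
\end{proof}

\section{Making the hair long}\label{sec:long}

This section is needed only for Theorem~\ref{thm:wada}, and is the only place where the rotation number changes.

\begin{prop}[Long hairs]\label{prop:long}
For every $\rho>0$, a partial configuration $(Y,g,D,\alpha)$ can be approximated by configurations in which $\alpha_0'$ passes within $\rho$ of every point of $\partial D$.
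\end{prop}
\begin{proof}
Let $L\subset\interior Y$ and $E\subset D$ be compact. We may assume that $L$ is symmetric, that $\alpha_0,\dots,\alpha_{m-1}\subset\interior L$, and that $\alpha_m$ starts at $\phi(1)$. Take $O$ from Observation~\ref{obs:hair}, so small that the pull-backs described there lie in $\interior L$. Choose $\delta>0$ so small that
\[ Q=\{e^u\colon|\re u|<\delta,\ |\im u|<\delta\} \]
satisfies $\phi(Q)\subset O\setminus L$, and that $Y$ coincides with $\ov D$ in $\phi(Q)$. Fix radii $e^{-\delta}<s_1<s_2<s_3<t<1$, where $E\subset\phi(B(s_1))$ and $s_1$ is close to $1$ in terms of $\rho$. Let $q$ be a large integer.

\emph{Step 1: a domain with spiral arms.}
Let $S$ be the union of $B(s_1)$ and $q$ straight \emph{wide arms}. These are sectors of opening $\pi/(2q)$, centred on the directions $(2j+1)\pi/q$. Each is closed off, between the radii $s_3$ and $t$, by a circular arc with a unique outermost point, and we take them to be rotations of one another. For small $\kappa>0$, let $S_\kappa$ be the union of $S$ and the $q$ \emph{thin arms}
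\[ \{\zeta\colon 0<|\zeta|<s_3,\ |\arg\zeta-2j\pi/q|<\kappa\}. \]
Let $\Theta$ rotate each circle $|\zeta|=s\in[s_1,s_2]$ through the angle $2\pi(s-s_1)/(s_2-s_1)$, and fix all other points. Then $V_0=\Theta(S)$ and $V_\kappa=\Theta(S_\kappa)$ are Jordan domains, invariant under rotation by $2\pi/q$. Let $\psi_0$ and $\psi_\kappa$ be their Riemann maps, fixing $0$ with positive derivative.

By Carath\'eodory's kernel theorem, $\psi_\kappa\to\psi_0$ locally uniformly as $\kappa\to0$. Let $\xi\in Q$ be the outermost point of the wide arm in direction $\pi/q$. Near $\xi$, all the domains are bounded by the same circular arc. By reflection and Vitali's theorem, $\psi_\kappa^{-1}\to\psi_0^{-1}$ uniformly near $\xi$. Hence there are $c<1$ and a neighbourhood $\mathcal N$ of $\xi$ such that, for small $\kappa$,
\[ \phi^{-1}(E)\subset\psi_\kappa(B(c)),\qquad \psi_\kappa(\ov B(c))\subset V_0, \]
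and every curve $\psi_\kappa([c,1)u)$, $|u|=1$, that meets $\ov{\mathcal N}$ lies in a compact subset of $Q$.

Fix such a $\kappa$. Choose $c<c_1<c_2<1$, with $c_1$ so close to $1$ that $\psi_\kappa(B(c_1))$ reaches beyond radius $s_2$ in the thin arms, and comes so close to $\xi$ that all points further out in that wide arm lie in $\mathcal N$.

\emph{Step 2: a map that rotates this domain.}
Following \cite{cheritat}, use Runge's theorem to approximate $\log(\psi_\kappa^{-1})'$ on a large compact subset of $V_\kappa$ by a polynomial $P$ in $\zeta^q$. Then $H(\zeta)=\int_0^\zeta e^{P}$ is entire, has no critical points, and commutes with rotation by $2\pi/q$. It has an inverse branch $\psi$ near $\ov B(c_2)$ that is as close to $\psi_\kappa$ as we wish. In particular, we may assume that $\psi(\ov B(c_2))\subset V_\kappa$ and $\psi(\ov B(c))\subset V_0$.

Let $\xi_0$ and $\xi_1$ be points of $\psi(\ov B(c_1))$ of maximal modulus in the straight ends of, respectively, the thin arm in direction $0$ and the wide arm in direction $\pi/q$. For $i=0,1$, write $\xi_i=\psi(c_1u_i)$ and $\sigma_i=\psi([c,c_1]u_i)$. If $\psi$ is close enough to $\psi_\kappa$, then:
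\begin{enumerate}[(i)]
\item $\phi^{-1}(E)\subset\psi(B(c))$, and $\sigma_1\subset Q$;
\item the radial rays running outwards from $\xi_0$ and $\xi_1$ do not meet $\psi(\ov B(c_1))$ again, and they stay in $Q$ until they have left $\ov\D$;
\item $\sigma_0$ passes within $1-s_1+2\kappa$ of every point of $\partial\D$.
\end{enumerate}
To see (iii), note that $\sigma_0$ starts in $V_0$, stays in $V_\kappa$ and ends beyond radius $s_2$ in a thin arm. So it traverses the whole spiral part of this arm.

Choose $p$ with $|\theta-p/q|\leq1/q$. Let $h$ be the time-$\tau$ map of the entire vector field $2\pi iH/H'$, followed by rotation through $2\pi p/q$. Then
\[ h(\psi(\zeta))=\psi(e^{2\pi i(p/q+\tau)}\zeta). \]
We take $\tau$ irrational, and so small that $h$ is defined on $\ov B(2)$ and within $1/q$ of this rotation there.

\emph{Step 3: gluing.}
Let $\Omega$ be a small symmetric neighbourhood of $Y\setminus\phi(Q)^*$, and put $W=\Omega\cup\phi(B(t))^*$. Take $r_1$ and $r_2$ so close to $1$ that $\ov W$ misses $\phi([r_1,r_2])$, and $\phi(\ov B(r_2))^*$ misses the points $0,g(0),\dots,g^m(0)$. These choices do not depend on $q$.

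As $q\to\infty$, the maps $h_q=\phi\circ h\circ\phi^{-1}$, extended by symmetry, tend to $g$ near $\phi(\ov B(r_2))$. Apply Lemma~\ref{lem:glue} with $u_q=g$. The resulting map $G$ is $C^1$-close to $g$, satisfies $G^m(0)=g^m(0)$, and acts as an irrational rotation on $\phi(\psi(B(c_2)))$. Put
\[ D_1=\phi(\psi(B(c_1))),\qquad Y_1=\Fill(L\cup\ov{D_1}^*). \]
Then $Y_1\subset Y$ and $Y_1$ misses $\phi(Q\setminus B(t))$, so $Y_1\subset W$. By (ii), the points $\phi(\xi_0)$ and $\phi(\xi_1)$ are free.

Form an arc in $O$ as follows. Starting from $\phi(\xi_0)$, run radially out to $\phi(\partial B(t))$, continue in $\phi(Q\cap\ov\D\setminus B(t))$ to $\phi(1)$, and then follow $\alpha_m$. By Observation~\ref{obs:hair}, we can pull this arc back $m$ times under $G$. We obtain a hair for $(Y_1,G,D_1)$, whose first arc starts at $\phi(h^{-m}(\xi_0))$.

Lemma~\ref{lem:straight} turns these data into a partial configuration. The conjugating map tends to the identity as $q\to\infty$, and is conformal near $\ov{D_1}$. We suppress it from the notation, and do the same with the map $w$ in the next step.

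\emph{Step 4: shrinking the disc.}
The orbit of $\phi(\xi_0)$ is dense in $\partial D_1$. By (i), it contains a free point $\phi(\psi(c_1u))$, close to $\phi(\xi_1)$, such that $\psi([c,c_1]u)\subset Q$. Use Lemma~\ref{lem:prolong} to prolong the hair so that its last arc starts at this point.

Now replace $D_1$ by $D'=\phi(\psi(B(c)))$. Extend each arc of the hair inwards to $\partial D'$, along the appropriate curve $\phi(\psi([c,c_1]v))$. These curves are pairwise disjoint, and the dynamics maps each to the next. Let $Y'$ be the fill of the union of $L$, $\ov{D'}^*$ and the copies of all extended arcs but the last. This is a subset of the set $Y^+$ from Lemma~\ref{lem:prolong}, so the function is holomorphic near it.

The extension of the last arc lies in $\phi(Q)$, and so misses $L$. The endpoint of this arc lies outside the full set $Y^+$. Hence the last arc meets $Y'$ only in its initial point, which is free, and we have a partial configuration.

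It approximates the original one, since $E\subset D'$, $L\subset Y'$, and $G$ is close to $g$ near $L$. (As $L$ was arbitrary, we may apply this to a slightly larger set in order to have $L\subset\interior Y'$.) The first arc of its hair contains $\phi(h^{-m}(\sigma_0))$, and $h^{-m}$ is close to a rotation. By (iii), this arc passes within $\rho$ of every point of $\partial D$.
\end{proof}

\section{Proof of Theorems~\ref{thm:wada} and~\ref{thm:brjuno}}\label{sec:proofs}

We use the theorem of Siegel and Brjuno \cite[\S11]{milnor}: a holomorphic germ with multiplier $e^{2\pi i\theta}$ is linearisable whenever $\theta$ is a Brjuno number.

\begin{lem}[The initial configuration]\label{lem:start}
For every Brjuno number $\theta$, there is a partial configuration with rotation number $\theta$.
\end{lem}
\begin{proof}
The polynomial $g(z)=1+\lambda(z^k-1)/k$ fixes $1$ with multiplier $\lambda=e^{2\pi i\theta}$. Let $D$ be a small invariant disc around $1$. Let $\alpha_0$ be the real segment from $\min(\ov D\cap[0,1])$ to $0$, and put $Y=(\ov D\cup\alpha_0)^*$.

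The segment $\alpha_1=g(\alpha_0)$ contains no real point and lies in the sector $|\arg z|<\pi/k$. It meets $\ov D$ only in its initial point, because $g^{-1}(\ov D)=\ov D^*$. So we have a partial configuration with $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wada}]
We construct partial configurations $(Y_n,g_n,D_n,\alpha^n)$ with $\ov B(n)\subset\interior Y_n$, for $n\geq 1$. The first is given by Lemma~\ref{lem:start} and Proposition~\ref{prop:extend}.

Given the $n$-th configuration, choose closed $g_n$-invariant discs $E_n\subset\interior E_n'$ with $E_n'\subset D_n$. We take $E_n$ so large that:
\begin{itemize}
\item every point of $\partial E_n$ is within $1/n$ of $\partial D_n$;
\item $E_n$ contains a point of modulus greater than $n$;
\item if $n>1$, then $E_n$ contains $E'_{n-1}$ and the set $C_{n-1}$ defined below.
\end{itemize}
The second condition can be met because free points lie on $\partial Y_n$. Choose $\eps_n>0$ less than $\eps_{n-1}/2$ (if $n>1$) and less than half the distance from $E_n$ to $\partial E_n'$.

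Apply Proposition~\ref{prop:long} and then Corollary~\ref{cor:wind}, both with $\rho=1/n$. The resulting disc contains a compact set $C_n$ that comes within $3/n$ of every point of $\omega\,\partial D_n$. Then apply Proposition~\ref{prop:extend} with $R=n+1$. We obtain the next configuration, and can ensure that
\[ E_n'\cup C_n\subset D_{n+1},\qquad |g_{n+1}-g_n|<\eps_n\quad\text{on }\ov B(n)\cup E_n'. \]

The functions $g_n$ converge locally uniformly to a symmetric entire function $f$, with $f(1)=1$ and $|f'(1)|=1$. The set $U=\bigcup E_n$ is an unbounded simply-connected domain, and is disjoint from $\omega U$. Since $|f-g_n|<2\eps_n$ on $E_n$, we have $f(E_n)\subset E_n'$, and hence $f(U)\subset U$.

By the Schwarz lemma, $f|_U$ is conjugate to a rotation. This rotation has infinite order, because $f$ is not injective on $\C$. So $U$ lies in a Siegel disc $\Delta$. As $\Delta$ is unbounded, $f$ is transcendental. The copies of $\Delta$ are Fatou components by symmetry, and they are distinct because $f$ is injective on $\Delta$.

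Let $y\in\partial U$. Then $y$ is a limit of points $y_n\in\partial E_n$, and $\omega y_n$ is within $4/n$ of $C_n\subset U$. So $\omega y\in\ov U$. On the other hand, $\omega y$ lies in the closure of $\omega\Delta$, and hence not in $\Delta$. Thus
\[ \omega\,\partial U\subset\partial U\setminus\Delta. \]
Since $\omega^k=1$, it follows that $\omega\,\partial U=\partial U$, and that $\partial U$ is disjoint from $\Delta$. Therefore $U=\Delta$, and all copies of $\Delta$ have the same boundary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brjuno}]
Repeat the construction, starting with rotation number $\theta$, but omit Proposition~\ref{prop:long}. Then every $g_n$ has rotation number $\theta$. As before, the limit $f$ is transcendental and has a Siegel disc $\Delta\supset U$, now with rotation number $\theta$.

Each step changes the first arc of the hair as little as we wish. So we can ensure that, for some fixed $r>0$, every $\alpha_0^n$ contains a point $x_n$ with $|x_n|=r$. By Corollary~\ref{cor:wind}, we can choose $C_n$ to come within $2/n$ of both $x_n$ and $\omega x_n$.

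Let $x$ be a limit point of $(x_n)$. Then $x$ and $\omega x$ both lie in $\ov\Delta$. Each also lies in the closure of another copy of $\Delta$, so both lie in $\partial\Delta$. These two points are distinct, and $f(x)=f(\omega x)$.
\end{proof}

\end{document}
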